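\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{conj}{Conjecture}[section]

\newcommand{\bC}{{\mathbb C}}
\newcommand{\bF}{{\mathbb F}}
\newcommand{\bK}{{\mathbb K}}
\newcommand{\bP}{{\mathbb P}}
\newcommand{\bQ}{{\mathbb Q}}
\newcommand{\bZ}{{\mathbb Z}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\cV}{{\mathcal V}}
\newcommand{\cZ}{{\mathcal Z}}
\newcommand{\fo}{{\mathfrak o}}
\newcommand{\x}{{\mathbf x}}
\newcommand{\p}{{\mathsf p}}
\newcommand{\ha}{\widehat a}
\DeclareMathOperator{\Exp}{Exp}
\DeclareMathOperator{\Log}{Log}

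\begin{document}

\title[GV polynomiality up to dimension five]
{Gopakumar--Vafa polynomiality for local toric Calabi--Yau manifolds
of dimension at most five}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the all-genus equivariant Gopakumar--Vafa invariants of a toric
Calabi--Yau fivefold, twisted by a class congruent to $c_2/2$, have no poles
except those caused by curves escaping to infinity. For canonical bundles of
toric Fano manifolds of dimension two, three and four this gives Laurent
polynomials with integer coefficients. Without the twist, restriction to a
subtorus introduces no prime other than $2$ in the denominators.
\end{abstract}

\maketitle

\section{Introduction}

The Gopakumar--Vafa invariants $N^g_\Sigma$ of a Calabi--Yau threefold are
obtained from its Gromov--Witten invariants $K^g_\Sigma$ by solving
\begin{equation}\label{GV3}
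\sum_{g}K^g_\Sigma\, t^{2g-2}=\sum_{k|\Sigma}\sum_g
\frac{N^g_{\Sigma/k}}{k}\Big(2\sin\frac{kt}{2}\Big)^{2g-2}.
\end{equation}
For the canonical bundle of a toric Fano surface, Peng \cite{P} proved that
$\sum_g(-1)^{g-1}N^g_\Sigma x^g\in\bZ[x]$. In dimension three this is now known
for toric \cite{K} and for compact \cite{IP,DIW} manifolds.

Building on Nekrasov and Okounkov \cite{NO}, Brini and Schuler \cite{BS} proposed
that \eqref{GV3} is a special case of a statement in dimension five. Let $X$ be
a smooth semiprojective toric Calabi--Yau fivefold. Let $T$ be the
four-dimensional torus preserving its volume form, and $L$ the character lattice
of $T$. Write $[w]=e^{w/2}-e^{-w/2}$. For $G\in\frac12H^4_T(X,\bZ)$ and
$\Sigma\ne0$ define $\Omega^G_\Sigma$ by
\begin{equation}\label{GV5}
\sum_{g\ge0}\int_{[\overline M_g(X,\Sigma)]^{vir}}\exp(\pi_*ev^*G)
=\sum_{k|\Sigma}\frac1k\,\psi_k\Omega^G_{\Sigma/k}.
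\end{equation}
The integrals are $T$-equivariant residues, $\pi$ is the universal curve, and
$\psi_k$ multiplies all weights by $k$. A priori $\Omega^G_\Sigma$ is only a
formal series. The same definition applies to any Calabi--Yau fivefold with a
volume preserving action of a torus $T'$ for which the residues exist.

\begin{conj}[Schuler \cite{S}]\label{conj}
$\Omega^0_\Sigma$ lies in the ring generated over $\bZ[\frac12]$ by $e^{w/2}$ and
$(1-e^{w/2})^{-1}$, for the nonzero weights $w$ of $T'$. If $T'$ has finitely many
orbits of dimension at most one, then $\frac12$ is not needed.
\end{conj}

Schuler proved this for skeletal actions with two opposite weights at each fixed
point, and for curves avoiding those two directions. The topological vertex
applies in that case. He asked whether, even there, powers of $2$ are the worst
denominators created by restricting the torus. For general weights one meets
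integrals of five Hodge classes; see \cite{GPS,HS}.

The substance of Peng's theorem is that the poles at roots of unity cancel.
Conjecture \ref{conj} allows all such poles. We show which of them must cancel.
Call $G$ \emph{quantized} on a compact invariant surface $B\subset X$ if
\[
\int_B\big(G+\tfrac12c_2(X)\big)\in\bZ ,
\]
and quantized if this holds for all $B$. This is Witten's flux condition
\cite{W}. The class $G=c_2^T(X)/2$ always satisfies it. Our main result is the
following.

\medskip\noindent
{\bf Theorem \ref{local}.} {\it Let $S$ be a smooth toric Fano variety of
dimension $2$, $3$ or $4$. Let $X=K_S\times\bC^{4-\dim S}$, with weights
$\epsilon_i$ on the second factor, and let $G$ be quantized. Then}
\[
P_\Sigma:=\Omega^G_\Sigma\prod_i[\epsilon_i]\ \in\ \bZ[e^{L/2}].
\]

For a surface one may take $G=0$, and the specialization
$\epsilon_2=-\epsilon_1$ is Peng's theorem. Theorem \ref{general} treats all $X$,
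and implies Conjecture \ref{conj} for all subtori of $T$, skeletal or not.
Section 6 shows that the condition on $G$ cannot be dropped. We do not prove the
conjecture for non-toric fivefolds.

The proof has two stages. The first is preparation. An all-genus flop identity
(Theorem \ref{flop}) determines all vertex contributions, and shows that they are
rational functions with cyclotomic denominators. The second stage is the pattern
theorem (Theorem \ref{pattern}). A pole comes from a pencil of curves on an
invariant surface, and we cancel the contributions of its two special fibres by
means of self-dual lattices of symmetric functions.

Several ingredients have precedents. For flop invariance see \cite{ILLW,KM}. Lemma
\ref{gap} is a gap property of the kind found in \cite{DLYZ}. Formula
\eqref{two} parallels the two-leg vertex of \cite{KOO}, and \eqref{rel} is a form
of the commutativity of screening charges in \cite{KN}. Legs are merged at
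special weights in \cite{LLLZ}. Admissible series come from \cite{KS,M}, and Lemma
\ref{lattice} was suggested by the walls of \cite{OS}.

Section 2 sets up localization. Section 3 expresses the vertices by symmetric
functions, and Section 4 computes the invariants of a local curve. The main
results are proved in Section 5, and Section 6 has examples. The flop identity is
proved in the appendix.

\section{Preliminaries}

\subsection{Partitions and infinite series}
Let $\Lambda=\bigoplus\Lambda_d$ be the ring of symmetric functions. We use
plethystic notation, with all $e^{w/2}$ and all counting variables as line
elements, and $\Exp f=\exp\sum_k\psi_kf/k$. A bar inverts all monomials. Put
$\ha(\sum n_we^w)=\prod[w]^{-n_w}$. Boxes $(i,j)$ of a partition have $i,j\ge0$.

Let $\bF$ be the field of rational functions in the weights. Genus $g$ is counted
with $u^{2g-2}$, and $e^w$ means $\exp(uw)$. Thus
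$\bK=\bQ(e^{L/2})\subset\bF((u))$.

If $J\subset L$ is a union of sublattices, let $\cR_J$ be $\bZ[e^{L/2}]$ with
$[w]$ inverted for $0\ne w\in J$, and put $\cR=\cR_L$. This is a $\lambda$-ring.
Indeed $E(y)=\Exp(yf/(1-e^w))$ satisfies $E(y)=E(e^wy)\Exp(yf)$, and solving for
its coefficients requires division only by the $1-e^{kw}$. Hence $\Exp$ and its
inverse $\Log$ preserve series over $\cR_J$.

\subsection{Graphs and localization}
A \emph{vertex} consists of five weights, its \emph{legs}, which generate $L$ and
have sum zero. An \emph{edge} joins a leg $s$ of one vertex to a leg $-s$ of
another whose remaining weights are the same modulo $s$. The fixed points and
compact invariant curves of $X$ form such a graph, but we use arbitrary ones.

Let $s$ be a leg and $w_1,\dots,w_4$ the other weights. A \emph{frame} on $s$ is
a tuple $(t_1,\dots,t_4)$ of sum zero with $w_i=t_i+n_is$, $n_i\in\bZ$. It
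\emph{points to} $w_i$ if $n_i=-1$ and the other $n_j$ vanish. A marking of
degree $k$ on this leg has
\[
z=\frac sk,\qquad \varepsilon=\frac1{k!\,z^k}\prod_i
\frac{\prod_{m\le0}(t_i+mz)}{\prod_{m\le n_ik}(t_i+mz)} .
\]
Each leg has a space of \emph{states} $\cF=\bF((u))[\p_1,\p_2,\dots]$, with
$\deg\p_k=k$. The series of a vertex is
\[
V=\exp\sum_{g\ge0,\,n\ge1}\ \sum_{n\text{ markings}}
\frac{u^{2g-2+n}}{n!}\int_{\overline M_{g,n}}
\frac{\prod_w w^{n-1}\Lambda_g^\vee(w)}{\prod_j(z_j-\psi_j)}\
\prod_j\frac{\varepsilon_j\p_{k_j}}{k_j}.
\]
Here $w$ runs over the five weights and
$\Lambda_g^\vee(w)=\sum_i(-1)^i\lambda_iw^{g-i}$. The unstable integrals of
$1/\prod(z_j-\psi_j)$ are $z_1$ and $1/(z_1+z_2)$. A leg is \emph{empty} if we take
its part of degree zero.

Along an edge we choose a common frame and pair the states by Wick's rule, with
$\langle\p_k,\p_l\rangle=k\delta_{kl}/t_1t_2t_3t_4$ and a factor $Q_e^{\deg}$. A
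change of frame rescales the $\p_k$, and we identify the state spaces
accordingly. Gluing all edges gives $Z=\sum Z_{\mathbf d}Q^{\mathbf d}$. By
virtual localization \cite{GP}, the generating series of the left side of
\eqref{GV5} is $\log Z$ at $Q_e=Q^{[C_e]}e^{\int_{C_e}G}$. So the
$\Omega^G_\Sigma$ are the coefficients of $\Log Z$.

We use the topological vertex \cite{LLLZ,MOOP} in the following form. Specialize
the weights to $(a,b,-\tau,v,-v)$, where $\tau=a+b$. Let the legs $\pm v$ be empty
and let $a,b$ point to each other. In the variables $p_k=\tau v\,\p_k$ the pairing
is the Hall pairing, and
\begin{equation}\label{TV}
V=\sum_\nu \mathsf e_\nu\, e^{\tau v(\mathsf C/a+\mathsf C'/b)}
\exp\sum_k\frac1k\Big(p_kp_k'-(-1)^{k}
\frac{Y_\nu(kv)p_k+Y_\nu(-kv)p'_k}{[kv]}\Big).
\end{equation}
The $\mathsf e_\nu$ form a graded basis of states on the third leg, with
$\mathsf e_\emptyset=1$. The operator $\mathsf C$ multiplies a Schur function by
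the sum of its contents, and $Y_\nu(v)=1+[v]^2\sum_{(i,j)\in\nu}e^{(j-i)v}$.

\subsection{Flops}
Let $w_{ij}=\beta_j-\alpha_i$ for $i,j\in\{1,2\}$, and let
$\kappa=w_{11}+w_{22}=-t_3-t_4$. Write $i'=3-i$. The graphs $Y_+$ and $Y_-$ have
one edge each, and vertices
\[
(\alpha_i-\alpha_{i'},w_{i1},w_{i2},t_3,t_4),\qquad\text{respectively}\qquad
(\beta_{j'}-\beta_j,w_{1j},w_{2j},t_3,t_4).
\]
Give the four \emph{outer} legs $w_{ij}$ the same frames in both graphs. Let $\xi$
be a linear form on their states of total degree $|\xi|$. Apply it to the glued
series of $Y_\pm$, divide by the series with all legs empty, and call the result
$Z^\pm_\xi(Q)$.

\begin{thm}\label{flop}
\emph{(a)} If the legs $t_3,t_4$ are empty, then
$Z^+_\xi(Q)=Q^{|\xi|}Z^-_\xi(1/Q)$. In particular this is a polynomial.

\emph{(b)} Fix the total degree on the two legs $t_3$ and that on the two legs
$t_4$, so that the $Z^\pm_\xi$ are vectors of some length $r$. Then the vectors
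$Z^+_\xi(Q)$ and the vectors $Q^{|\xi|}Z^-_\xi(1/Q)$ satisfy the same linear
relations over $\bF((u))[Q]$. Any $r+1$ of them satisfy a nontrivial one.
\end{thm}

\section{Symmetric functions}

\subsection{Basis}
For a frame $t$ put $\Theta=[t_1][t_2][t_3][t_4]$.

\begin{prop}\label{basis}
For each leg $s$ and frame $t$ there is a graded linear identification of $\cF$
with $\Lambda\otimes\bF((u))$, in an alphabet $U$, with these properties. The
pairing is $\langle\Exp(AU),\Exp(A'U)\rangle=\Exp(AA'/\Theta)$. A vertex with only
two nonempty legs, which point to each other and have sum $t_i$, is
\begin{equation}\label{two}
\Exp\big(\Theta UU'+[t_i](U+U')\big).
\end{equation}
The identification and its inverse have poles only along $st_1t_2t_3t_4=0$.
\end{prop}

\begin{proof}
A \emph{strip} is a row of vertices with colours $i_1,i_2,\dots\in\{1,2,3,4\}$.
The $m$-th vertex has left leg $-s_{m-1}$, right leg $s_m=s_{m-1}+t_{i_m}$, and
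legs $t_j$ for $j\ne i_m$. Its edge variables are $y_{m+1}/y_m$. By Theorem
\ref{flop}(a), exchanging two neighbours of different colours preserves the
coefficients of $\log Z$, apart from powers of the variable between them.

Consider two vertices of colours $1,2$, and pass a vertex of colour $3$ through
both. This shows that their $\log Z$ is invariant under $s_0\mapsto s_0+t_3$. Its
coefficients are rational functions, so they do not depend on $s_0$. At $s_0=t_3$
formula \eqref{TV} applies to both vertices, with $(\tau,v)=(-t_4,-t_3)$ and
$(-t_3,-t_4)$. The operators $\mathsf C$ cancel, and $Z=\Exp(Q/[t_3][t_4])$.

Next glue a strip of colour $i$ on the left to a strip of colour $j\neq i$.
Exchanging the two blocks negates the degree on the middle edge. So a monomial of
$\log Z$ involving that edge must at some step be a power of the flopped
variable. Divide the state of each block by its part of degree zero. The two
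states then pair to $\Exp([t_i][t_j]\,\Theta^{-1}\sum y_m^{-1}\sum y_{m'})$.

This pairing has rank $\dim\Lambda_d=\dim\cF_d$ in degree $d$. We may therefore
declare the left states of colour $1$ to be $\Exp([t_1]U\sum y_m^{-1})$, and use
the dual identification on the right. This determines in turn the right states of
colours $j\ne1$, all left states, and the right states of colour $1$. All have the
same form. Adding one vertex to a strip of its colour gives \eqref{two}.

The states of colour $i$ have denominators only in the $t_j$ and in the span of
$s,t_i$. As $i$ is arbitrary, the last claim follows, for the inverse by duality.
\end{proof}

From now on we use these coordinates. The maps between the coordinates of two
frames are called \emph{transitions}. They are products of \emph{elementary} ones,
between two frames pointing to different legs of one vertex.

Since the $h_n$ generate $\Lambda$, the coefficients of \eqref{two} have the
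following \emph{spanning property} over any $\lambda$-ring in which the $[t_j]$ are
units: those of degree $d\ge1$ in $U$ and of degree less than $d$ in $U'$ span
$\Lambda_d$.

\subsection{The vertex with three legs}
Fix $t_3,t_4$. Put $q_i=e^{t_i}$, $\gamma=(q_3q_4)^{1/2}$ and $\Delta=[t_3][t_4]$.
Let $v_s$ be the vertex of colour $2$ with nonempty legs
\[
a=t_1,\qquad b=s+t_2,\qquad c=-s .
\]
Let $c,b$ point to each other, with alphabets $U,U'$. Let $C_d$ be the part of $V$
of degree $d$ on $a$. Write $\x=x_1+\dots+x_d$, $I=1-\Delta\x$ and
$\delta=\prod(-x_i)$.

\begin{prop}\label{phi}
There is a linear map $\varphi_s$ from symmetric Laurent polynomials in $\x$ to
states on $a$ such that $\varphi_s(\delta f)=\varphi_{s+t_1}(f)$ and
\begin{equation}\label{three}
C_d=\varphi_s\Exp\big(\Theta UU'+[t_2](\bar IU+IU')\big).
\end{equation}
Let $\varphi'$ be this map for the next vertex of colour $1$, with degree $r$ on
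its leg $t_2$. For every polynomial $f$ in the power sums $p_k$, $k\ne0$, we have
\begin{equation}\label{rel}
(\varphi_s\otimes\varphi')\Big((\cN_0-\cN_\infty)\,
f\Big[\x+\frac{[t_1]}{[t_2]}\frac{\x'}{y}\Big]\Big)=0 .
\end{equation}
Here $\cN_0,\cN_\infty$ are the expansions at $y=0,\infty$ of
\[
\cN=\prod_i(1-yx_i)\prod_j(1-y/x'_j)\prod_{i,j}\zeta(yx_i/x_j'),
\qquad \zeta(y)=\Exp(\Delta y)=\zeta(1/y).
\]
\end{prop}

\begin{proof}
Put $v_s$ at position $1$ in a strip whose other vertices have colour $1$. Let
$g_s$ be the ratio of the parts of degree $d$ and $0$ on $a$. It is a symmetric
series in the $y_m$ on the right and in the $y_m^{-1}$ on the left, and it
determines $C_d$. By Theorem \ref{flop}(a),
\[
g_s(\dots;y,\dots)=y^dg_{s+t_1}(\dots,y^{-1};\dots).
\]
So $g_s$ has degree at most $d$ in each variable. With no vertices on the left,
$g_s=\varphi_s\prod_{m,i}(1-y_mx_i)$ defines $\varphi_s$ on polynomials. The top
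coefficient in $y$ gives the rule for $\delta$, which extends $\varphi_s$ to Laurent
polynomials. The same identity then shows that a vertex on the left inserts
$\prod_i(1-1/yx_i)$. This is \eqref{three}. Substituting \eqref{three} for both
vertices in Theorem \ref{flop}(a) gives \eqref{rel}.
\end{proof}

Let $L_3=\langle a,b,c\rangle$. We consider together all vertices with three legs
in $L_3$ and empty legs $t_3,t_4$, and all frames containing $t_3,t_4$. We use two
rings. The first is $\cR_3=\cR_J$ with $J=L_3\cup\bZ t_3\cup\bZ t_4$. The second,
$\cO$, is the $\bQ[q_3^{\pm1/2},q_4^{\pm1/2}]$-algebra generated by all
$[k(\kappa-w)]/[kw]$ with $w\in L_3\setminus\bZ\kappa$, localized at the ideal of
functions vanishing on $\kappa=0$. States over either ring are written in the
alphabet $[t_1]U$. The pairing is then perfect and the spanning property holds.

\begin{lemma}\label{trans}
If all $C_r$ with $r<d$ are defined over one of these rings, then the transitions
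in degrees at most $d$ are invertible over it.
\end{lemma}

\begin{proof}
Let $c$ be empty. If $b$ points to $a$, the vertex is \eqref{two}, and its
coefficients of degree $r<d$ on $a$ span the states of degree at most $d$ on $b$. If
$b$ points to $c$, the same states are coefficients of $C_r$. Exchanging $a$ and $c$
gives the inverse.
\end{proof}

\begin{lemma}\label{span}
Over $\bQ((v))$, the ideal generated by the $h_n[Y_\nu U]$ with $n\ge d>|\nu|$
contains $\Lambda_k$ for all $k\ge d$. Here $p_n[Y_\nu]=Y_\nu(nv)$ and $u=1$.
\end{lemma}

\begin{proof}
Otherwise take $f\ne0$ orthogonal to the ideal, of least degree $k\ge d$. Its
derivatives are also orthogonal to the ideal. So $f=\sum c_\mu(v)p_\mu$, where all
parts of $\mu$ are at least $k_0=k-d+1$. Normalize so that the $c_\mu$ are power
series, not all zero at $v=0$. We have
$\sum_\mu c_\mu\prod_jY_\nu(\mu_jv)=0$ for $|\nu|<d$.

Write $\log Y_\nu(v)=\sum_{n\ge2}k_n(\nu)v^n$. Then $k_n$ is shifted symmetric of
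degree $n-1$, with top term a nonzero multiple of $\sum\nu_i^{n-1}$. A shifted
symmetric function of degree less than $d$ is determined by its values for
$|\nu|<d$ \cite{OO}. So the monomials $\prod k_{n_i}$ with $\sum n_i\le d$ are
independent on these $\nu$. Expanding modulo $v^{d+1}$, we get
$\sum c_\mu(0)F(\mu)=0$ for each symmetric function $F$ of degree at most $d$.

For a given $\mu$, let $F$ be the symmetrization of
$\prod_i x_i\prod_{m=k_0}^{\mu_i-1}(x_i-m)$. Its degree is at most $d$, and among our
partitions it is nonzero only at $\mu$. Hence all $c_\mu(0)$ vanish, a
contradiction.
\end{proof}

\begin{prop}\label{overO}
All $C_d$ are defined over $\cO$.
\end{prop}

\begin{proof}
Let $l,k$ be the degrees on $c,b$. We use induction on $d$, then on $l+k$. By Lemma
\ref{trans} we may change frames in degrees at most $d$. If $l,k<d$, we permute the
legs and use the induction on $d$. So by symmetry assume $k\ge d$.

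Glue to $b$ a vertex of colour $1$, with degree $r<d$ on $t_2$ and degree
$l'\le k-d$ on its right leg. Theorem \ref{flop}(a) expresses the term of middle
degree $k$ through terms of smaller middle degree, and flopped terms of middle
degree $k'\le l+d+r+l'-k$. In the latter, $C_d$ has degrees $k',l'$ with
$k'+l'<l+k$. So all these pairings lie in $\cO$.

It remains to see that the states we glued span $\Lambda_k$ over $\cO$. By
Nakayama's lemma this can be checked at $\kappa=0$. There it follows from
\eqref{TV}, Lemma \ref{span} and the last claim of Proposition \ref{basis}.
\end{proof}

\subsection{Vertices with more legs}
For a framed leg put
\[
\chi=\Big(\sum w_i^2-\sum t_i^2-s^2\Big)\Big/2s\ \in L .
\]
To \emph{normalize} a vertex we multiply its part of degree $d$ on each leg by
$e^{d\chi/2}$. Normalized vertices glue to $\widetilde Z$, which is $Z$ with $Q_e$
multiplied by $e^{-\int_{C_e}c_2^T/2}$. A direct computation shows that, after
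normalizing, the terms in Theorem \ref{flop}(a) differ by the factor
\begin{equation}\label{flux}
e^{\kappa d-\sum d_{ij}w_{ij'}},
\end{equation}
where $d_{ij}$ are the outer degrees and $d$ is the degree on the edge of $Y_+$.

\begin{prop}\label{rational}
All normalized vertices and transitions are defined over $\bQ(e^L)$.
\end{prop}

\begin{proof}
The normalized form of \eqref{two} is
$\Exp(q_i^{-1}\Theta UU'+(1-q_i^{-1})(U+U'))$. This series, the pairing and
\eqref{flux} are defined over $\bQ(e^L)$. The proofs of Lemma \ref{trans} and
Proposition \ref{overO} determine transitions and three-leg vertices from them by
linear equations. This settles those cases.

We next claim that the states on one leg separate the states on the other legs.
Suppose that a nonzero form $\eta$ on the other legs kills $V$. Divide by the one-leg
series, and extract $n$ markings of degrees $k_j$ on the first leg. Each
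coefficient in $u$ is a rational function of the $z_j=s/k_j$, so it vanishes
identically. Its pole at $z_j=-z'$, for a marking $z'$ on another leg, comes only
from the unstable term. The residue says that $\eta$ with that marking removed also
kills $V$. Repeating this, we find that a nonzero constant kills $V$, which is
absurd.

Now use Theorem \ref{flop}(b), first with the legs $t_4$ empty and then in general.
By the claim there are forms $\xi_1,\dots,\xi_r$ on the legs $w_{12},w_{21}$, defined
over $\bQ$, with $Z^-_{\xi_i}(0)$ independent. Let $\xi$ be such a form on the legs
$w_{11},w_{12}$. In $Z^\pm_{\xi_i}$ and $Z^-_\xi$ each vertex has only one nonempty
outer leg, so these series are known by induction.

The coefficients expressing $Z^-_\xi$ through the $Z^-_{\xi_i}$ are therefore Laurent
series over $\bQ(e^L)$. They are also rational in $Q$, so they lie in $\bQ(e^L)(Q)$.
Hence $Z^+_\xi$ is defined over $\bQ(e^L)$. Finally, the leg $t_3$ of the second
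vertex of $Y_+$ produces all states on the edge, by \eqref{two}. This recovers the
first vertex.
\end{proof}

\section{Invariants of a local curve}

\subsection{An explicit formula}
Glue the leg $a$ of $v_s$ to the vertex $v^*$ with legs $-a,b+a,c+a,t_3,t_4$. Let
$\varphi^*$ be the map of Proposition \ref{phi} for $v^*$, and put
$A_d(f,g)=\langle\varphi_sf,\varphi^*g\rangle\in\cO$. Elements of $\cO$ expand as
power series in $z=e^{-s}$, with coefficients rational in $q_1^{1/2},q_3^{1/2},
q_4^{1/2}$.

For $\lambda\vdash d$ and $\pi:\lambda\to\bZ$ put
$\x_\pi=\gamma\sum_{(i,j)\in\lambda}q_3^iq_4^jq_1^{-\pi_{ij}}$. Write $\x_\lambda$ for
the case $\pi=0$. Let $T(\x)=\gamma(\x+\bar\x-\Delta\x\bar\x)$ and
\[
V_\lambda(f)=\sum_\pi(zq_2^{-1/2})^{|\pi|}W_\pi f(\x_\pi),\qquad
W_\pi=(-1)^{|\pi|}\,\ha\Big(\frac{T(\x_\pi)-T(\x_\lambda)}{1-q_1^{-1}}\Big).
\]
The sum is over reverse plane partitions. Let $V^*_\lambda$ be the same series with
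$q_1$ inverted in $W_\pi$ and $\x_\pi$.

\begin{thm}\label{explicit}
$A_d(f,g)=\sum_{\lambda\vdash d}\ha(T(\x_\lambda))\,V_\lambda(f)V^*_\lambda(g)$.
\end{thm}

\begin{proof}
For $d=1$, formula \eqref{two} gives $\varphi_s(x)/\varphi_s(1)=[s]/[s+\kappa]$. By
the $q$-binomial theorem and the rule for $\delta$, $\varphi_s$ is then proportional
to $V_{(1)}$. We first extend this to all $d$.

\emph{Step 1. Modulo $z$, the coordinates of $\varphi_s$ in a suitable basis are the
evaluations at the $\x_\lambda$.} Use induction on $d\ge2$. In \eqref{rel} we may
then evaluate $\x'$ at a row or column of length $l<d$. So $\varphi_s|_{z=0}$ kills an
ideal modulo which $R(y)=\prod(1-yx_i)$ satisfies
\begin{equation}\label{div}
R(y)\ \Big|\ R(q_3y)R(q_4^ly)\prod_{j<l}(1-\gamma q_4^jy)\qquad(1\le l<d),
\end{equation}
and the same with $q_3,q_4$ exchanged.

Consider a point of this scheme. By the case $l=1$, each $x_k$ is some
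$\gamma q_3^iq_4^j$ with $i,j\ge0$ and $i+j<d$, and $\gamma$ occurs at most once. Let
$m_{ij}$ be the multiplicities. For $i\ge1$, the case $l=j+1$ gives
$m_{ij}\le m_{i-1,j}$. With the symmetric inequality this shows that the point is
some $\x_\lambda$. Its roots are simple. So the same cases give $x_{00}=\gamma$,
$x_{ij}=q_3x_{i-1,j}$ and $x_{ij}=q_4x_{i,j-1}$ in the completed local ring, and the
scheme is reduced. By Lemma \ref{trans} and the spanning property,
$\varphi_s|_{z=0}$ has rank $\dim\Lambda_d$. Step 1 follows.

\emph{Step 2. $V_\lambda$ satisfies \eqref{rel} for $r=1$.} Up to a scalar,
$\varphi'$ is the sum over $m\ge0$ of the evaluations at $x'=\gamma q_2^{-m}$, with
weights
\[
(\gamma zq_2^{-1/2})^m\prod_{i=1}^m\frac{[t_1+it_2]}{[it_2]} .
\]
Replace $\x_\lambda$ by a generic point, and sum over all $\pi_{ij}\ge-1-i-j$ with
$|\pi|+m$ fixed. Each term $\cN_0-\cN_\infty$ is a sum over the simple poles
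$yx/x'=\gamma^{\pm1}$, where $x$ is one of the $x_i$.

The pole with exponent $+1$ for $(x,m)$ coincides with the pole with exponent $-1$
for $(q_1x,m+1)$, and there the arguments of $f$ agree. Let $\pi^-$ be $\pi$ lowered
by one at the box of $x$. Then
\[
\frac{W_\pi}{W_{\pi^-}}=\gamma q_1^{1/2}\,\frac{1-1/\gamma q_1x}{1-\gamma/x}
\prod_{x_k\ne x}\frac{\zeta(\gamma q_1x/x_k)}{\zeta(\gamma x_k/x)} .
\]
At the pole, $(1-yx)/(1-q_1yx)=q_1^{-1/2}[t_1+(m+1)t_2]/[(m+1)t_2]$. The residues of
$\zeta(y)dy/y$ at $\gamma^{\pm1}$ are opposite. Hence the two contributions cancel.
For $m=0$ the pole with exponent $-1$ is absent. There remain the poles with
exponent $+1$ at boxes where $\pi_{ij}=-1-i-j$.

Let the generic point tend to $\x_\lambda$ along a generic line. The remaining
residues of $\cN$ stay finite, since $\pi_{i-1,j-1}\ne\pi_{ij}$. Counting trivial
weights, $W_\pi$ vanishes to order $n_0+n_1-n_2$. Here $n_0=1$ if $\pi_{00}<0$ and
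$n_0=0$ otherwise, $n_1$ counts the unit steps along which $\pi$ decreases, and $n_2$
counts such steps $(1,1)$.

A decreasing diagonal step has a decreasing unit step on each side. Choosing one
on the side of larger $i-j$ is injective, and misses any decreasing unit step with
least $i-j$. So $W_\pi\to0$ unless $\pi$ is a reverse plane partition. Step 2
follows.

\emph{Step 3. $\varphi_s=\sum_\lambda V_\lambda\,\mathsf f_\lambda$ for a basis
$\mathsf f_\lambda$ over power series in $z$.} In coordinates, the rule for $\delta$
reads $\varphi(\delta f)(z)=M(z)\varphi(f)(z/q_1)$, where $M$ is a transition. By Step
1, $M(0)$ is diagonal with entries $\delta(\x_\lambda)$, which do not involve $q_1$.
So a change of basis $1+O(z)$ makes $M$ constant.

Suppose that a coordinate now differs from $V_\lambda$ by $z^n\varphi_0+\cdots$, with
$n\ge1$. By Step 2, $\varphi_0$ kills the ideal of \eqref{div} for $l=1$. It also kills
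the multiples of $\delta-q_1^{-n}\delta(\x_\lambda)$. These have no common zero, so
$\varphi_0=0$.

\emph{Step 4.} We now have $A_d(f,g)=\sum E_{\lambda\mu}(z)V_\lambda(f)V_\mu^*(g)$.
Replacing $s$ by $s+t_1$ turns $A_d(f,g)$ into $A_d(\delta f,g/\delta)$. So
$E_{\lambda\mu}(z/q_1)=E_{\lambda\mu}(z)\delta(\x_\lambda)/\delta(\x_\mu)$, and $E$ is
constant. Put
\[
\cZ=\sum_dQ^dA_d\big(\Exp(IU/\Delta),\Exp(\bar IU'/\Delta)\big).
\]
This is the series of a strip with outer legs $b$ and $c+a$, written in other
frames and rescaled alphabets. By \eqref{two} there are transitions $M,M'$,
invertible over $\cO$, such that
\begin{equation}\label{ZZ}
\cZ=(M\otimes M')\Exp\frac{U+U'+Q(1-\rho U)(1-U'/\rho)}{\Delta},\qquad
\rho=\frac{[s]}{[s+\kappa]} .
\end{equation}
At $z=0$ we have $\rho=\gamma$.

By \cite{GHT}, the modified Macdonald polynomials in $q_3,q_4$ satisfy
\begin{gather*}
\Exp(I_\lambda U/\Delta)=\nabla\big(\Exp(U/\Delta)H_\lambda[1-\gamma U]\big),\\
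\sum_\lambda\ha(T(\x_\lambda))H_\lambda[U]\bar H_\lambda[U']=\Exp(UU'/\Delta).
\end{gather*}
Here $I_\lambda=1-\Delta\x_\lambda$, and $\nabla$ is a graded automorphism whose
determinants are signed monomials. Thus the claimed values of $E$ give \eqref{ZZ}
at $z=0$, with $\nabla\otimes\bar\nabla$ in place of $M\otimes M'$.

Assume that $M(0)=\nabla$, $M'(0)=\bar\nabla$ and $E$ is as claimed in degrees less
than $d$. By the first identity, the parts of degree less than $d$ of the series
$\Exp(I_\lambda U/\Delta)$, $\lambda\vdash d$, are independent. So $E$ is as claimed in
degree $d$. Next compare the terms of degree less than $d$ in $Q$ and $U'$. They show
that $M(0)\nabla^{-1}$ fixes $\Exp(I_\lambda U/\Delta)$ for $|\lambda|<d$. The parts of
degree $d$ of these series span $\Lambda_d$. So $M(0)=\nabla$ in degree $d$, and
likewise for $M'$.
\end{proof}

\subsection{Denominators}
Theorem \ref{explicit} is the $K$-theoretic localization formula on the spaces of
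quasimaps from $\bP^1$ to $\mathrm{Hilb}^d(\bC^2)$; see \cite[\S\S4, 6]{O}. The
variable $z$ counts the degree $n$, and $\x$ is $\gamma$ times the dual tautological
bundle. The class integrated is
\[
\cO^{vir}\otimes(-1)^n\gamma^{-d}\det R\Gamma(\x\otimes K_{\bP^1}^{1/2})^{-1}
\otimes f(\x_0)g(\x_\infty).
\]
These spaces are proper over $\mathrm{Sym}^d\bC^2$. Hence the coefficients in $z$
have only denominators $[kt_3]$ and $[kt_4]$. This remains true if we insert
$\lambda$-operations on the class $(\x_0-\x_\infty)/(1-q_1)$, which is
$R\Gamma(\x(-1))$ up to a unit.

\begin{prop}\label{overR}
All $C_d$ are defined over $\cR_3$. The elementary transition between $t$ and
$(t_1+s,t_2-s,t_3,t_4)$ and its inverse have denominators $[w]$ only for $w$ in
$\langle s,t_1\rangle$, $\langle s,t_2\rangle$, $\bZ t_3$ or $\bZ t_4$.
\end{prop}

\begin{proof}
Let $f,g$ have integer coefficients. Then $A_d(f,g)$ is rational in $z$, and its
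Taylor coefficients lie in the factorial ring just described. By Fatou's lemma its
reduced numerator and denominator $B(z)$ are polynomials over that ring, with
$B(0)=1$.

Each $W_\pi$ is a product of boundedly many Pochhammer symbols in $q_1$ and their
inverses, of length at most $|\pi|$. For almost all $(q_1,q_3,q_4)$ of modulus one
these symbols are $\exp(o(|\pi|))$, by the ergodic theorem and \cite{HL}. So $B$ has
no root in $|z|<1$. Its coefficients are then bounded on the compact torus, and
hence are Laurent polynomials. By Jensen's formula $B$ has Mahler measure one. Such
an integer polynomial is a signed monomial times a product of cyclotomic
polynomials in monomials \cite{B}.

Let $q_3\to0$ or $\infty$ with $q_1$ and $q_3q_4$ fixed. The factors of $W_\pi$ pair up
as $[w+t_2]/[w]$, so the Taylor coefficients of $A_d(f,g)$ have degree bounded
independently of $n$. Thus the coefficients of $B$ are bounded in both limits, and
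$B$ involves only $L_3$. So $A_d(f,g)\in\cR_3$.

Assume the first claim for $r<d$. By Lemma \ref{trans} and the spanning property,
every state over $\cR_3$ is some $\varphi^*g$. By duality $\varphi_sf$ is defined over
$\cR_3$.

The transition is therefore invertible over $\cR_3$, with
$L_3=\langle s,t_1,t_2\rangle$. Factor it through the frame $(t_1+s,t_2,t_3-s,t_4)$.
If $w\in L_3$ involves both $t_1$ and $t_2$, neither factor has a pole at $[w]=0$.
\end{proof}

Suppose that $w$ belongs to the frames of all legs of a series $K$, and put $q=e^w$.
Call $K$ \emph{admissible} if $(1-q)\Log K$, written in the alphabets $(1-q)U$, has
coefficients in $\cR\otimes\bQ$ without poles where $q$ is a root of unity. By
Mellit's theorem \cite{M} for the modifier $1-q$, pairing two alphabets of an
admissible series gives an admissible series.

\begin{prop}\label{adm}
For $w=t_3$, the three-leg vertex and the kernels of all transitions which fix
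$t_3$ are admissible.
\end{prop}

\begin{proof}
Consider $v_s$ glued to $v^*$, with all four outer legs. The class integrated is
$\cO^{vir}$ times a graded determinant and exterior algebras of tautological
classes. So it is factorizable over $\mathrm{Sym}\,\bC^2$. By
\cite[Lemma 5.3.4]{O}, its $\Log$ is the Euler characteristic of a class on $\bC^2$.
Hence this glued series is admissible.

Suppose that $\Log K$ has the required form in degrees less than $d$ on one leg.
Glue that leg to \eqref{two}. The part $f$ of degree $d$ contributes $f[1+U']$ to the
new $\Log$, up to units in the rescaled alphabets. The other terms of this degree
are admissible by Mellit's theorem. Now $f\mapsto f[1+U']-f[U']$ is injective on
$\Lambda_d$. So $f$ has the required form if the glued series does in degrees less
than $d$ in $U'$.

Use induction on $d$. Apply this first to a transition, using $C_r$ for $r<d$ as in
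Lemma \ref{trans}. Then apply it to the leg $a$ of $v_s$, using the first paragraph.
\end{proof}

\section{The polynomiality of Gopakumar--Vafa invariants}

Fix a primitive $w\in L$ and put $q=e^w$. Let $D$ be a prime divisor of
$\bQ[e^{L/2}]$ on which $q$ is a root of unity of order $n$, and let $\fo$ be its
local ring. \emph{Regular} means defined over $\fo$. All vertices are now
normalized.

\subsection{Poles of one vertex}
A \emph{plane} of a vertex is the span of two of its legs. A leg is \emph{resonant}
if it lies in a plane containing $w$. The \emph{lattice} of a frame is
$\Lambda\otimes\fo$.

\begin{lemma}\label{lattice}
\emph{(1)} On a nonresonant leg, or on a leg $\pm w$, all frames have the same
lattice.

\emph{(2)} Let $\pm w=\sigma s+mt_1$ with $m>0$. All frames with $\sigma\le0$ have the
same lattice $\Lambda^+$, and all frames with $\sigma>0$ have the same lattice
$\Lambda^-$. The lattice $\Lambda^+$ is dual to $\Lambda^-$ of the opposite leg.

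\emph{(3)} Let $w=n_aa+n_bb+n_cc$. If $n_bn_c\ne0$ then $\varphi_s$ is regular. If
$w=\pm a$ then $\varphi_s$ maps onto the lattice.
\end{lemma}

\begin{proof}
Proposition \ref{overR} gives (1) for nonresonant legs. It also shows that in (2) the
lattice $\Lambda(\sigma)$ depends only on $\sigma$ when $\sigma\ne0$.

Suppose $n_b=n_c$, so that $D$ does not involve $z$. Then all $A_d(f,g)$ are regular.
We claim that $M,M'$ in \eqref{ZZ} are invertible over $\fo$. If this holds below
degree $k$, then they are regular in degree $k$, by \eqref{ZZ} and the spanning
property. Their determinants are products of cyclotomic factors and become signed
monomials at $z=0$. So they are units, which proves the claim.

It follows that the images of $\varphi_s$ and $\varphi^*$ contain the lattices of the
strip frame. By duality they equal them. This proves (3) when $n_b=n_c$. For $w=a$,
the symmetry between $b$ and $c$ gives the rest of (1), and $M$ identifies the
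lattices for $\sigma=0$ and $\sigma=-1$.

Suppose $n_b\ne0$ and $n_b\ne n_c$. We have
$\varphi_s(f)=\varphi_{s+kt_1}(\delta^{-k}f)$. For large $k$ this is a coefficient of
the vertex $(a,b+ka,c-ka)$ with its second leg empty and its third leg nonresonant.
By \eqref{two} it is regular in the frame pointing to $c-ka$. If $n_c\ne0$ then $a$
is nonresonant, which completes (3). If $n_c=0$ and $n_b>0$ we get
\begin{equation}\label{far}
\varphi_s(f)\in\Lambda(\sigma)\qquad\text{for }\sigma\ll0 .
\end{equation}

Finally let $\sigma<0$. We prove $\Lambda(\sigma)=\Lambda(\sigma-m)$ by induction on the
degree. These are the lattices of the leg $s$ of a vertex $(s,t_1,t_2-s,t_3,t_4)$,
when it points to the third and to the second leg. The first lattice is spanned by
two-leg vertices using the third leg. By (3) these lie in the second lattice. The
second is spanned by two-leg vertices with smaller degree on $t_1$. These lie in the
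first, by \eqref{far} and the induction hypothesis for the leg $t_1$. The case
$\sigma>0$ is dual.
\end{proof}

\begin{lemma}\label{merge}
Every vertex is defined over $\cR$. If neither $w$ nor $-w$ is one of its legs, then:

\emph{(1)} If $w$ lies in no plane, the vertex is regular.

\emph{(2)} Let $w$ lie in the plane of $a,b$. Let $\ell$ be a $\bK$-linear form on
states of bounded degree on $a,b$. If $\ell(V)$ is regular whenever at most one
other leg is nonempty, then $\ell(V)$ is regular.
\end{lemma}

\begin{proof}
We use induction on the number of nonempty legs, for all $w$ at once. For three legs
use Proposition \ref{overR} and Lemma \ref{lattice}(3). Note that (2), with Lemma
\ref{lattice} and \eqref{two}, implies:
\begin{enumerate}
\item[$(*)$] $V$ is regular if $a,b$ point to each other, or if $b$ is empty and $a$
points to a leg other than $b$.
\end{enumerate}

Let $c,d$ be two legs, both pointing to a third leg. On the subtorus $H_j$ given by
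$c=jd$, a marking of degree $k$ on $d$ has the same $z$ as one of degree $jk$ on $c$.
By the definition of $V$ and Proposition \ref{basis},
\begin{equation}\label{Dj}
V=\cD_jV'\qquad\text{on }H_j .
\end{equation}
Here $V'$ has $d$ empty, and the linear map $\cD_j$ does not depend on the states of
the other legs. Keeping only the third leg and using \eqref{two}, we express $\cD_j$
through a three-leg vertex, with coefficients in its ring $\cR_3$. By $(*)$ and Lemma
\ref{lattice}(2), applied to $c-jd$, neither that vertex nor $V'$ has a pole on
$[k(c-jd)]=0$.

Write an entry of $V$ as $A/B$, in lowest terms over $\bZ$. By \eqref{Dj} its
restriction to $H_j$ has cyclotomic denominator. A component of $A=B=0$ lying in two
different $H_j$ is cyclotomic in each. So for large $j$ the restriction of $B$ has
Mahler measure one. These measures tend to that of $B$ \cite{BGMP}. Hence
$A/B\in\cR$ by \cite{B}.

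For (1) and (2), take $c,d$ nonresonant. A pole along $D$ would restrict to a pole
along $D\cap H_j$ for almost all $j$. So by \eqref{Dj} and induction it is enough to
check that no polar divisor of $V'$ or $\cD_j$, other than $D$, contains a component
of $D\cap H_j$. The weight of such a divisor lies in the rational span of $w$ and
$c-jd$.

Write $w$ as a combination of the five legs. It lies in a plane exactly when three
coefficients are equal. Suppose first that they take at least three values. We can
then choose $c,d$ nonempty so that the other three coefficients are distinct. For
large $j$ our span meets the planes only in multiples of $w$ and of $c-jd$. It meets
the weights inverted for $\cD_j$ only in multiples of $c-jd$. This is what we need.

The remaining case is $\pm w=a+b$. Let $c,d$ point to $a$. The assertion on $\cD_j$
still holds. Let $e$ be the fifth leg, pointing to $c$. The span meets the planes in
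two more lines, those of $e+(j+1)d$ and $je+(j+1)c$. Along the first, $V'$ is regular
by $(*)$, since $d$ is empty. For the second, the frames on $c$ pointing to $a$ and to
$e$ have $\sigma=j+1$ and $\sigma=1$. They have the same lattice, so $(*)$ applies
again.
\end{proof}

\subsection{Pattern theorem}
Call two framed legs \emph{matched} if their weights and frames agree modulo $w$, and
the frames have first entries $w$ and $-w$. They are related by an automorphism
$\iota$ of $L$ with $\iota w=-w$ and $\iota\equiv1$ modulo $w$. Let $U,U^*$ be their
alphabets, and put
\[
\cG=\fo\big[(1-q^k)p_k[U],\ p_k[U]+p_k[U^*]\ :\ k\ge1\big].
\]
For several pairs, $\cG$ denotes the completed tensor product. We need three facts.
\begin{enumerate}
\item[(G1)] $\cG$ is dual to the algebra $\cG$ of the opposite pair of legs.
\item[(G2)] $\cG$ is preserved by derivatives in the $p_k$ of either alphabet. It is
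preserved by $p_k[U^*]\mapsto y^kp_k[U^*]$ if $y\in\fo$ and $y^n=1$ on $D$.
\item[(G3)] If $K$ is admissible and defined over $\bQ(e^L)$, then
$K[U]\,\iota K[U^*]$ is a unit of $\cG$.
\end{enumerate}
For (G1), the Gram matrix of the two generators of degree $k$ is invertible over
$\fo$, since $\Theta^{-1}+\iota\Theta^{-1}$ has no pole at $q=1$. Fact (G2) is checked
on the generators. For (G3), use $(1-q)^{-1}+(1-q^{-1})^{-1}=1$ and
$(1-q^{-1})U^*\equiv(1-q)U$ modulo $(1-q)\cG$. By Proposition \ref{adm} and (G3),
$\cG$ does not depend on the choice of matched frames.

\begin{lemma}\label{section}
Let an edge of weight $w$ and of fixed degree join $v$ to $\iota v$. The glued
series, in the four matched pairs of remaining legs, lies in $\cG$.
\end{lemma}

\begin{proof}
Let $\tau\in\bZ^4$ list the degrees of the normal bundle; their sum is $-2$. Fix the
set of nonempty pairs, which we may assume contains a pair $b$.

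If the claim holds for $\tau_1,\tau_2,\tau_3$ and all $v$, then it holds for
$\tau_1-\tau_2+\tau_3$. To see this, choose derivatives on the leg $b$ whose values at
zero form a basis of the lattice on the edge. This is possible by Lemma
\ref{lattice}. The derivatives of the series form a matrix $A_{v,v'}$ whose constant
term is invertible over $\fo$. Since the edge has rank equal to its size,
$A_{v_1,v_4}=A_{v_1,v_2}A_{v_3,v_2}^{-1}A_{v_3,v_4}$. The same holds with no derivatives
at $v_1,v_4$. Now use (G2).

Suppose only $b$ is nonempty. Let $\mathbf y_0,\mathbf y_\infty$ be the alphabets
$\x/\gamma$ of the two vertices. By \eqref{three}, the claim says that the pairing of
the two maps $\varphi$ is regular on the algebra generated by
\begin{equation}\label{alg}
p_k[\mathbf y_0],\qquad (p_k[\mathbf y_0]-p_k[\mathbf y_\infty])/(1-q^k)\qquad(k\ge1).
\end{equation}
If $\tau$ is supported on $b$ and one other direction, this follows from the
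properness in Section 4.2, after inserting powers of $\delta$. These $\tau$ generate
all others.

For two pairs we must also allow $k<0$ in \eqref{alg}. But $p_{-k}$ is a polynomial in
$p_k,p_{2k},\dots$ divided by $\prod x_i^k$, which is another such polynomial. So it is
enough to invert $\delta$ at both ends, and this only changes $v$ and $\tau$.

For three or four pairs, take two of them, $c$ and $d$, and suppose
$\tau_c=\tau_d=0$. These $\tau$ again generate all others. Let $c,d$ point to a leg
other than $\pm w$. Then \eqref{Dj} holds at both vertices on the same $H_j$. The span
of $w$ and $c-jd$ meets the planes only in these two lines. The map
$\cD_j\otimes\iota\cD_j$ preserves $\cG$ along $D\cap H_j$. Indeed the product of the
two series \eqref{two} spans $\cG$, and its image lies in $\cG$ by (G3). We conclude by
induction, as in Lemma \ref{merge}.
\end{proof}

A \emph{node} is a vertex with legs $a,b$ such that $w=m'a+mb$ and $m,m'>0$. The
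\emph{multiplicities} of $a,b$ are $m,m'$. A \emph{chain} for $w$ is a path of edges
joined at nodes, whose first and last edges have multiplicity one. These two edges
are left open, with frames containing $w$. Each node may have one more leg, paired
with a regular state. Put $Q^{\mathbf m}=\prod Q_e^{m_e}$.

\begin{lemma}\label{chain}
Let $K,K^*$ be the series of chains for $w,-w$ with matched ends. If
$Q^{\mathbf m}=yQ^{\mathbf m^*}$ with $y$ as in \emph{(G2)}, then $KK^*\in\cG$.
\end{lemma}

\begin{proof}
Let $K_0$ be the kernel of a single edge whose frames agree modulo $w$ with the ends
of the first chain. We have $KK^*=(K\,\iota K_0)(K_0K^*)/(K_0\,\iota K_0)$. So by (G3)
and symmetry we may assume that the second chain is one edge. By (G2) we may take
$y=1$. Let $\cF^*$ be the states of that edge and $d^*$ their degree. Let
$\Lambda^*\subset\cF^*$ be the lattice, and $\Lambda^*_0$ the lattice dual to that of
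the opposite leg. It is generated by the $(1-q^k)p_k[U^*]$.

Consider all nodes with the same plane as our chain and the same other weights
modulo that plane. For a leg of multiplicity $m$, grade $\cF\otimes\cF^*$ by
$d+md^*$. We construct graded lattices $\cG\subset\cF\otimes\cF^*$, by induction on
$m$, such that:
\begin{enumerate}
\item[(i)] opposite legs have dual lattices;
\item[(ii)] each node, acting trivially on $\cF^*$, maps $\cG$ into the completion of
$\cG$;
\item[(iii)] the terms of lowest $d^*$ of elements of $\cG$ include
$\Lambda^+\otimes\Lambda^*_0$, and those of highest $d^*$ include $1\otimes\Lambda^*$.
\end{enumerate}
The lemma then follows from (ii).

For $m=1$ take the lattice defined above. Property (iii) is read off from the
generators. A node with $m=m'=1$ is \eqref{three} with $t_2=w$. By Lemma
\ref{lattice}(3), it is a regular combination of derivatives, multiplications by
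$(1-q^k)p_k$, and $q^{-d}$. So (ii) follows from (G2).

Let $s$ be a leg of multiplicity $m\ge2$. Take a node $v=(s,b,c_1,c_2,c_3)$ with
$w=m's+mb$ and $0<m'<m$. Let $\cG(v,i)$ be the graded span of the image of $\cG$ under
$v$, with regular states on $c_i$. Let $\cG(v)\subset\cG(v,i)$ be the span with $c_i$
empty. Let $v_i$ be the node with legs $-s,b+s,c_i+s$ and the other $c_j$ unchanged.
Its leg $b+s$ has multiplicity $m-m'$.

Flop the edge from $v$ to $v_i$. We get a node with multiplicities $m',m-m'$, whose
third leg leads to a vertex with no plane containing $w$. The degree of that leg
depends only on the gradings $d+md^*$. Along $\mathbf m$ the factor \eqref{flux} equals
$q$, and $q^{d^*}$ preserves all our lattices. So by induction and Lemma
\ref{merge}(1),
\[
\langle\cG(v,i),\cG(v_i,i)\rangle\subset\fo .
\]

By (iii), Lemma \ref{lattice}(2) and \eqref{two}, the lowest terms of $\cG(v)$ include
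$\Lambda^+\otimes\Lambda_0^*$. Using the leg $c_i+s$ instead, the highest terms of
$\cG(v_i,i)$ include $\Lambda^-\otimes\Lambda^*$. These two lattices are dual. So
$\cG(v)$ and $\cG(v_i,i)$ contain bases whose Gram matrix is block triangular in $d^*$
and invertible over $\fo$. Hence $\cG(v)=\cG(v,i)$ is the dual of $\cG(v_i,i)$. By
symmetry $\cG(v_i,i)=\cG(v_i)$.

Thus $\cG(v)$ is dual to $\cG(v_i)$ for all three $i$. Applying this twice, $\cG(v)$ is
unchanged when we add $s$ to one $c_i$ and subtract it from another. These moves
connect all choices of $v$. So $\cG=\cG(v)$ depends only on the leg. It satisfies (i)
and (iii). It satisfies (ii) in one direction by construction, and in the other by
duality.
\end{proof}

Call $w$ \emph{unbounded} if some invariant surface in $X$ has a proper equivariant
map onto a line of weight $\pm w$. Let $B$ run over the compact invariant surfaces
whose plane of weights contains $w$. Let $\mathbf m_B$ be the divisor on $B$ of the
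character $w$.

\begin{thm}\label{pattern}
Suppose that $w$ is not unbounded. Let $y_B\in\fo$ satisfy $y_B^n=1$ on $D$. Then for
every degree vector $\mathbf d$,
\[
\sum_{(l_B)}\ \prod_By_B^{l_B}\ \widetilde Z_{\mathbf d+\sum l_B\mathbf m_B}\ \in\ \fo .
\]
\end{thm}

\begin{proof}
We first enlarge the graph. Close each noncompact leg $\pm w$ by a new vertex. Then
take each noncompact surface whose plane contains $w$ and which has an edge of weight
other than $\pm w$. Complete its fan, and extend the normal weights so that their sum
with the tangent weights is zero.

The original fan has convex support, which is not a half plane bounded by $w=0$. So
the new divisor $\mathbf m_B$ has coefficients of both signs on the new edges. The
$\mathbf m_B$ have disjoint supports. Hence, with degree zero on the new edges, the sum
is unchanged. Now every resonant edge has weight $\pm w$ or lies on the boundary
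polygon of exactly one $B$.

Cut all nonresonant edges and insert dual regular bases. Vertices with no resonant
edge are regular, by Lemma \ref{merge}. By the same lemma we may assume that each
other vertex without a leg $\pm w$ has just one leg outside its polygon.

Suppose that $\mathbf m_B$ has opposite signs on the edges $a,b$ at such a vertex, and
let $c$ be the third leg. The regular states on $c$ are spanned by attaching the
vertex $(-c,a+c,b+c)$, with regular states on its leg $a+c$. Flop this edge. The
polygon is blown up at the vertex and $\mathbf m_B$ is pulled back. By \eqref{flux},
$y_B$ changes by a power of $q$. By Euclid's algorithm, finitely many such steps
replace the change of sign by an edge of weight $\pm w$. In the last step the leg
$a+c$ is resonant, and its states are dual to $\Lambda^+$. So they lie in $\cG$, by
Lemma \ref{lattice}(2).

Each polygon now consists of two edges of weight $\pm w$, a chain for $w$ and a chain
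for $-w$. The sum is a coefficient in a pairing of the series of Lemmas \ref{section}
and \ref{chain}. It is regular by (G1).
\end{proof}

\subsection{Main results}
Let $\Phi_k$ be the $k$-th cyclotomic polynomial.

\begin{thm}\label{general}
For any $X$ and $G$, the series $\Omega^G_\Sigma$ is an element of $\bZ[e^{L/2}]$
divided by a product of factors $\Phi_k(e^{w/2})$ with $w$ primitive. In each factor,
either $w$ is unbounded, or $k$ is even and $w$ lies in the plane of a compact
invariant surface on which $G$ is not quantized.
\end{thm}

\begin{proof}
By Proposition \ref{overR} and Lemma \ref{merge}, $Z$ is defined over $\cR$. Hence so
is $\Log Z$.

Let $w$ be primitive and not unbounded, and let $D$ be given by $\Phi_k(e^{w/2})$. The
class of $\mathbf m_B$ in $H^2_T(B)$ is $\pm w$. So each coefficient of $Z$, at
$Q_e=Q^{[C_e]}e^{\int_{C_e}G}$, is a combination of the sums in Theorem \ref{pattern}
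with monomial coefficients and with
\[
y_B=q^{\pm\int_B(G+c_2/2)} .
\]
We have $y_B^n=1$ on $D$ if $G$ is quantized on $B$, and also if $k$ is odd. Thus $Z$ is
regular for all odd $k$, and for all $k$ if $G$ is quantized on every such $B$. Both
properties are preserved by all the operations $\psi_m$, so they pass to $\Log Z$.
Gauss's lemma finishes the proof.
\end{proof}

\begin{thm}\label{local}
Let $S$ be a smooth toric Fano variety of dimension $2$, $3$ or $4$. Let
$X=K_S\times\bC^{4-\dim S}$ and let $G$ be quantized. Then
$P_\Sigma=\Omega_\Sigma^G\prod_i[\epsilon_i]\in\bZ[e^{L/2}]$.
\end{thm}

\begin{proof}
Since $K_S$ is negative on curves, the only unbounded weights are the $\pm\epsilon_i$.
If there are any, each vertex has at most three edges. By Proposition \ref{adm} and
Mellit's theorem, $Z$ is then admissible for each $w=\epsilon_i$. So $P_\Sigma$ has no
factor $\Phi_k(e^{\epsilon_i/2})$ in its denominator. Theorem \ref{general} excludes
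all other factors.
\end{proof}

\begin{cor}
Conjecture \ref{conj} holds for $X$ and every subtorus $T'\subset T$ whose fixed loci
in all $\overline M_g(X,\Sigma)$, $\Sigma\ne0$, are compact. If $G$ is quantized,
$\Omega^G_\Sigma$ has integer coefficients on every such $T'$.
\end{cor}

\begin{proof}
The invariants of $T'$ are restrictions of those of $T$. No unbounded weight vanishes
on $T'$, since the fibres over the line would form a noncompact fixed family. A factor
in Theorem \ref{general} with $w|_{T'}\ne0$ restricts to an allowed denominator. If
$w|_{T'}=0$, then $k$ is even and $\Phi_k(1)$ is $1$ or $2$. In that case $G$ is not
quantized, and $T'$ has infinitely many orbits of dimension at most one on the surface.
\end{proof}

\section{Some examples}

Let $S$ be a toric Fano surface. Then $\int_Sc_2(X)=12-2K_S^2$ is even, so $G=0$ is
quantized. Put $\epsilon_1=-\epsilon_2=it$ and let the torus act trivially on $K_S$.
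Mumford's relation turns \eqref{GV5} into \eqref{GV3}, and
\[
-P_\Sigma=\sum_g(-1)^{g-1}N^g_\Sigma\,[\epsilon_1]^{2g}.
\]
The left side is an integral Laurent polynomial in $e^{\epsilon_1}$, by Theorem
\ref{local} and Proposition \ref{rational}. The right side is even in $\epsilon_1$. So
we recover Peng's theorem.

For an invariant curve $C$ of degree one, \eqref{two} gives the contribution
$\ha(R\Gamma(C,N_C))$. Indeed this holds for a strip, and an elementary change of the
normal bundle multiplies both sides by the same $[t_j]/[t_i]$. For lines in $\bP^2$ we
get $P_1=e^{\epsilon_1+\epsilon_2}+1+e^{-\epsilon_1-\epsilon_2}$.

Now let $X=K_{\bP^4}$. Here $c_2=-15H^2$, so $G=kH^2/2$ is quantized exactly when $k$ is
odd. Let $e_1,e_2$ be the Chern classes of the dual tautological bundle on the
Grassmannian of lines. The obstruction bundle has Euler class
$24e_1^4+58e_1^2e_2+9e_2^2$. The first Pontryagin class of the virtual tangent bundle is
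$18e_2-27e_1^2$. Summing over the invariant lines, the nonequivariant limit of
$\Omega^G_1$ is
\[
\int(24e_1^4+58e_1^2e_2+9e_2^2)\Big(\frac{k^2e_1^2}{8}+\frac{27e_1^2-18e_2}{24}\Big)
=\frac{245k^2+1515}{8}.
\]
This equals $220$ for $k=1$, and is an integer exactly when $k$ is odd. So Theorem
\ref{local} fails without the condition on $G$.

\appendix
\section{Proof of the flop identity}

We prove Theorem \ref{flop}. We enlarge the field $\bF$ when convenient; this does not
affect linear dependence.

\subsection*{Givental's formula}
The graphs $Y_\pm$ are those of the two resolved conifolds times $\bC^2$. A marking
inserts $\varepsilon[p]/(z-\psi)$, where $p$ is its fixed point. Identify the
equivariant cohomology $H$ of either conifold with linear polynomials in $\sigma$,
where $\sigma=\alpha_i$ or $\beta_j$ at the fixed points. The pairings agree. Both
quantum products are given by $\prod(\sigma-\alpha_i)=Q\prod(\sigma-\beta_j)$, where
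$1/Q$ is the variable of $Y_-$.

We use the mirror theorem, the descendent--ancestor relation and the higher genus
formula for torus actions; see \cite{G}. In terms of ancestors the insertion is
$\varepsilon v/(z-\psi)$, where $v=S(z)[p]$ and $S(z)$ is invertible. The unstable terms
are $z(v,1)$ and $(v,v')/(z+z')$. At the point $\alpha_i$, the vector $Q^{\alpha_i/z}v$
solves the quantum equation $zQ\partial_Q=\sigma*$, and
\begin{equation}\label{hyp}
(v,1)={}_2F_1\Big(-\frac{w_{i1}}z,-\frac{w_{i2}}z;1+\frac{\alpha_i-\alpha_{i'}}z;Q\Big).
\end{equation}
For $z=w_{ij}/k$ this is a polynomial of degree $k$, with top coefficient
$\varepsilon_-/\varepsilon_+$. Comparing exponents at infinity gives
$\varepsilon_+v_+=Q^k\varepsilon_-v_-$.

The ancestor correlators are sums over stable graphs, built from two formal solutions
$\phi(z)\exp(\mathsf u/z)$ of the quantum equation. The series $(\phi,1)$ are the
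stationary phase expansions of the integral with phase
\[
\sum X_m+\alpha_1\log X_1+\alpha_2\log X_2-\beta_1\log X_3-\beta_2\log X_4
\qquad\text{on }X_1X_2=QX_3X_4 .
\]
At $Q=0$ and at $Q=\infty$ it splits into three Gamma integrals. Their Stirling series
are the normalizations required for $Y_+$ and for $Y_-$. The factor $\bC^2$ adds
$\Lambda^\vee(t_3)\Lambda^\vee(t_4)$ at each vertex, and constant factors which we omit.

So the ancestor correlators of $Y_\pm$ are the same rational functions of $Q$. Their
poles can lie only at $Q=1$ and on the discriminant of the quantum relation. The
discriminant is irreducible and contains $\{Q=0,\ \alpha_1=\alpha_2\}$. The Taylor
coefficients at $Q=0$ are regular at $\alpha_1=\alpha_2$, since the fixed loci stay
compact. Hence the only pole is $Q=1$.

\subsection*{The point $Q=1$}
Put $\mu=1-Q$. One critical point stays finite and nondegenerate, and gives a series
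$\phi_0$ regular at $\mu=0$. For the other, substitute
\[
(X_m)=\frac\rho\mu(Qxy,1,-x,-y),\qquad x=1+\mu^{1/2}x',\quad y=1+\mu^{1/2}y' .
\]
Up to a constant, the phase tends to $\rho(x'y'-1)-\kappa\log\rho$, and the volume form
is $\mu$ times a regular one. So the second series is also regular, and its pairing
with $1/\mu$ has a limit depending only on $\kappa$ and $z$.

The residue of the quantum equation at $\mu=0$ has eigenvalues $0$ and $\kappa/z$, the
first with eigenvector $1$. So the second series is $r(z)\phi_\infty(z)$, where
$\phi_\infty$ is constant in $z$ at $\mu=0$. In the Frobenius recursion, the coefficient
of $\mu^m$ is found by inverting a matrix with eigenvalues $mz$ and $\kappa+mz$. It has
no pole at $z=0$, since $\phi_\infty$ is a power series in $z$. Therefore
\[
\phi_\infty(-\psi)=\phi_\infty|_{\mu=0}+\sum_{k\ge1}\rho_kb_k,\qquad
b_k=\frac{\mu^k}{\kappa-k\psi},\quad\rho_k\in H[[\mu]].
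\]
Up to a constant and a factor $\exp(O(\mu)/z)$, the series $(\phi_\infty,1)$ is
\[
\frac{\mu}{\kappa+z}\ {}_2F_1\Big(1+\frac{w_{21}}z,1+\frac{w_{22}}z;2+\frac\kappa z;\mu\Big).
\]
Hence $r(z)$ depends only on $\kappa$. Also $\rho_k(0)$ is a nonzero multiple of $1$,
provided $w_{21}/\kappa$ and $w_{22}/\kappa$ are not rational numbers.

Absorb $r(z)$ into the class at the vertices of type $\infty$. This class then depends
only on $t_3,t_4$. A leg at such a vertex carries $(\phi_\infty(-\psi),v)/(z-\psi)$. An
edge between vertices of types $i,j\in\{0,\infty\}$ carries
\[
E_{ij}(\psi,\psi')=\frac{\delta_{ij}-(\phi_i(-\psi),\phi_j(-\psi'))}{\psi+\psi'} .
\]
Let $h=(\phi_\infty(-\psi),1)$. The vertex itself is
\[
\cV^h_{g,n}(f_1,\dots,f_n)=\sum_m\frac{h(0)^{2-2g-n}}{m!}
\big\langle f_1,\dots,f_n,\big(\psi-\psi h/h(0)\big)^{\otimes m}\big\rangle_g .
\]

Let $\cH$ be the space of sums $\sum c_kb_k$ with $c_k\in\bF[[\mu]]$. Then $h\in\cH$, with
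$c_1$ a unit. By partial fractions, each edge lies in $\cH$ in every variable at a vertex
of type $\infty$. Suppose that $v$ comes from a solution regular at $\mu=0$, as it does for
outer legs. The pairing of solutions for $z$ and $-z$ is constant, and the exponents
differ. So $(\phi_\infty(-z),v)=0$, and the leg is
\begin{equation}\label{leg}
\sum_k\frac{(\rho_k,v)}{z-\kappa/k}\,b_k\ \in\ \cH .
\end{equation}

\begin{lemma}\label{gap}
For $n\ge1$, $2g-2+n>0$ and $f_i\in\cH$, the series $\cV^h_{g,n}(f_1,\dots,f_n)$ has no
pole at $\mu=0$.
\end{lemma}

\begin{proof}
First specialize to $w_{11}=-t_3$, $w_{22}=-t_4$, and write $h^\circ$ for $h$. Formula
\eqref{TV} applies to both vertices of $Y_+$, with $(\tau,v)=(-t_4,-t_3)$ and
$(-t_3,-t_4)$. The operators $\mathsf C$ on the edge cancel. So the connected correlators
with markings on $w_{12}$ are polynomials in $Q$.

Use induction on $3g-3+n$. All graphs with an edge are regular, and so is the vertex of
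type $0$. Hence $\cV^{h^\circ}_{g,n}$ is regular on the legs \eqref{leg} with
$z=w_{12}/m$. Modulo $\mu$, their coefficients form a Cauchy matrix with rescaled rows and
columns. So their span is dense in $\cH$, and the lemma holds for $h^\circ$.

In general, $\cH$ is unchanged by a change of the coordinate $\mu$. Choose the coordinates
so that $\psi h$ and $\psi h^\circ$ both equal $-\mu$ at $\psi=\infty$. Then
$f=\psi(h^\circ-h)$ lies in $\cH$ and is $O(\mu^2)$. By the dilaton equation,
\begin{equation}\label{taylor}
\cV^h_{g,n}(f_1,\dots,f_n)=\sum_m\frac1{m!}\cV^{h^\circ}_{g,n+m}(f_1,\dots,f_n,f,\dots,f).
\end{equation}
This converges $\mu$-adically, and each term is regular.
\end{proof}

So all correlators with outer markings are polynomials in $Q$. Together with
$\varepsilon_+v_+=Q^k\varepsilon_-v_-$, this proves part (a).

\subsection*{Proof of part (b)}
Remove the invertible operators $S(z)$ from the legs $t_3,t_4$. Both families then become
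one family of vectors $g_\xi$ over $\bF[Q,1/\mu]((u))$, with poles of order at most $|\xi|$
at infinity. This proves the first assertion.

Put $\mathcal A=\bF[[\mu]]((u))$. We claim that all $g_\xi$ lie in the $\mathcal A$-span of
one basis of $\bF((\mu))((u))^r$. For each $z=t_3/k$ or $t_4/k$, use the basis of $H[[\mu]]$
consisting of $\phi_\infty(z)$ and a regular solution. Call markings of the first kind
singular. The others satisfy \eqref{leg}.

A singular leg at a vertex of type $i$ carries
$\delta_{i\infty}/(z-\psi)+E_{i\infty}(\psi,-z)$. So we may attach it only to vertices of
type $\infty$, with the function $1/(z-\psi)$, if we allow those vertices to be unstable.
Their values are then $zh(-z)$, and $f(-z)$ when there is a second argument $f$.

Fix the two total degrees of the singular markings. Let $\cC^h(f_1,\dots,f_n)$ be the
following vector, indexed by the choices of these markings. Distribute all arguments among
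vertices $u^{2g-2}\cV^h_g$, each having a singular marking, and sum the products. These
vectors have order in $u$ bounded below. Let $\mathcal W^h$ be their
$\bF[[\mu,u]]$-span for $f_i\in\cH$, closed under $\mu$-adic convergence of each coefficient
in $u$. By Lemma \ref{gap}, for any fixed nonsingular markings the vector of correlators
lies in $\mathcal A\mathcal W^h$. Formula \eqref{taylor} also holds for the unstable
vertices, so $\mathcal W^h\subset\mathcal W^{h^\circ}$.

Now take the special weights of Lemma \ref{gap}. By \eqref{hyp} and Euler's transformation,
the markings on $t_4$ at $\alpha_1$ and on $t_3$ at $\alpha_2$ are singular, up to constants
and one common scalar factor. These are the third legs in \eqref{TV}. In the basis
$\mathsf e_\nu\otimes\mathsf e_{\nu'}$, adding markings on $w_{12}$ multiplies each coordinate
by a polynomial in $Q$. So these vectors lie in the $\mathcal A$-span $\mathcal M$ of one
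basis.

The same holds for their parts in which each component has a singular marking. Modulo
$u\mathcal W^{h^\circ}$, such a part is $\cC^{h^\circ}$ of the legs \eqref{leg}, plus terms
with fewer arguments. These legs are dense in $\cH$. By induction on the number of arguments,
and then on the power of $u$, we get $\mathcal W^{h^\circ}\subset\mathcal M$. This proves the
claim.

The leading coefficients in $u$ of vectors in this span have poles of order at most some $C$
at $\mu=0$. So the vectors in it over $\bF[Q,1/\mu]((u))$, with poles of order at most $m$ at
infinity, form a space of dimension at most $r(m+C+1)$ over $\bF((u))$. Given $r+1$ vectors
$g_\xi$, that space contains $(r+1)m+O(1)$ of their multiples $Q^ig_\xi$. For large $m$ these
are dependent. \qed

\end{document}
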